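\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage[body={14cm,22cm}]{geometry}
\usepackage{mathtools,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand\sm[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
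\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Bianchi modular symbols with a prescribed denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Let $F$ be an imaginary quadratic field with $w$ roots of unity.
  We show that the modular symbols with a single denominator $\fq$ generate the integral homology of level $\Gamma(\fn)$ or $\Gamma_1(\fn)$, up to a cyclic quotient of order dividing $w$.
  This holds for all but finitely many $\fq$ with $\varphi(\fq)\geq\varepsilon\nm{\fq}$, so in particular for all but finitely many primes and prime powers.
  Over $\QQ$ the quotient is trivial.
  For class number one we deduce that a Bianchi newform of weight two has, to every large prime conductor, twists whose algebraic $L$-values are $\ell$-adic units.
  Examples show that the factor $w$ does occur.
\end{abstract}

\tableofcontents

\section{Introduction}
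Let $F$ be an imaginary quadratic field or $\QQ$, and let $\OO$ be its ring of integers.
The first homology of a compactified Bianchi manifold or modular curve is generated by paths between cusps.
We ask whether the cusps with one prescribed denominator are enough.

By Birch's formula, this is a question about the non-vanishing modulo a prime $\ell$ of twisted $L$-values of a given conductor.
If the conductor may be chosen freely, such non-vanishing is due to Stevens~\cite{stevens} and Ash--Stevens~\cite{ash_stevens} over $\QQ$, and to Namikawa~\cite{namikawa} over imaginary quadratic fields.
Mazur and Rubin conjectured that the modular symbols of an elliptic curve with denominator $q$ become equidistributed modulo suitable primes $\ell$ as $q\to\infty$; see~\cite[Conjecture~B]{lee_sun}.
This is known on average over the denominator by Lee--Sun~\cite{lee_sun} and Constantinescu--Nordentoft~\cite{cn}, who also treat hyperbolic manifolds of higher dimension.
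For a density-one set of integers $q$, generation follows from the work of Bettin et al.~\cite{bettin}.

Less is known for individual denominators.
Over $\QQ$, Kim and Sun~\cite{kim_sun} studied the powers of a fixed prime $p$.
Recently He and Yan~\cite{he_yan} proved that the symbols with denominator $p^n$ take every admissible value in a given finite quotient once $n$ is large.
Over imaginary quadratic fields, Kwon~\cite{kwon1} showed that the symbols whose denominator is a large prime power span a subgroup of finite index, and he obtained non-vanishing results for a positive proportion of the twists in a vertical family~\cite{kwon2}.
To our knowledge, no bound on this index independent of the denominator was known in the Bianchi case.
We obtain the optimal bound, and we allow composite denominators.

We begin with the consequence for $L$-values.
Write $\nm{\cdot}$ for the absolute norm of an ideal or an element.
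Suppose that $F$ is imaginary quadratic of class number one and let $f$ be a cuspidal newform over $F$ of weight $2$, level $\fn$ and trivial character.
For a prime $\fL$ of $\overline{\QQ}$, choose $\Omega_{\fL}\neq 0$ such that the periods of $f$ on $\Gamma_1(\fn)$, divided by $\Omega_{\fL}$, are $\fL$-integral and not all in $\fL$.
For a prime element $q$ and a non-trivial character $\chi$ of $(\OO/q)^\times$ that is trivial on $\OO^\times$, put
\[
  \LL(f,\chi)=\frac{G(\chi)\,L(f,\bar\chi,1)}{\Omega_{\fL}},
\]
where $G(\chi)$ is the Gauss sum.
The normalisations are given in Section~\ref{lval_sec}.

\begin{thm}\label{lval_thm}
  Let $f$ be as above and let $n\geq 0$.
  For all but finitely many prime elements $q$ the following holds.
  For every prime $\fL$ not dividing $\nm{q}-1$, there are more than $n$ characters $\chi$ of conductor $q$ such that $\LL(f,\chi)$ is a unit at $\fL$.
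\end{thm}
The exceptional set does not depend on $\fL$, and there is no hypothesis on the residual Galois representation.

From now on the class number is arbitrary.
Let $w$ be the number of roots of unity in $F$ if $F$ is imaginary quadratic, and put $w=1$ if $F=\QQ$.
For a congruence subgroup $\Gamma$ of $\SL_2(\OO)$, let $H(\Gamma)$ be the quotient of $\Gamma$ by the subgroup generated by the commutators and the stabilisers of the cusps $x\in\PP^1(F)$.
This is a finitely generated abelian group.
If $\Gamma$ is torsion-free, it is $H_1(X_\Gamma,\ZZ)$, where $X_\Gamma$ is the hyperbolic manifold of $\Gamma$ with one point added at each cusp.
If $x'=\gamma x$ with $\gamma\in\Gamma$, the \emph{closed symbol} $\{x,x'\}$ is the class of $\gamma$ in $H(\Gamma)$.

The \emph{denominator} of $x\in F$ is the ideal $\{c\in\OO\mid cx\in\OO\}$.
For a non-zero ideal $\fq$, let $\Lambda_\fq(\Gamma)$ be the subgroup of $H(\Gamma)$ generated by the closed symbols $\{x,x'\}$ in which both $x$ and $x'$ have denominator $\fq$.
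Put $\varphi(\fq)=\#(\OO/\fq)^\times$.

\begin{thm}\label{main_thm}
  Let $\Gamma$ be $\Gamma(\fn)$ or $\Gamma_1(\fn)$, let $\varepsilon>0$ and let $m\geq1$ be coprime to $w$.
  For all but finitely many ideals $\fq$ with $\varphi(\fq)\geq\varepsilon\nm{\fq}$ the following statements hold.
  \begin{enumerate}[label=\alph*)]
    \item The group $H(\Gamma)/\Lambda_\fq(\Gamma)$ is cyclic of order dividing $w$.
    \item Every class in $H(\Gamma)/mH(\Gamma)$ is represented by a single closed symbol between two cusps of denominator $\fq$.
  \end{enumerate}
\end{thm}
The ideal $\fq$ need not be coprime to $\fn$, and the torsion of $H(\Gamma)$ is included.
The condition on $\varphi(\fq)$ covers all ideals with a bounded number of distinct prime factors.
Part~b) has the following consequence in the direction of the conjecture of Mazur and Rubin.

\begin{cor}\label{main_cor}
  Let $\ell\nmid w$ be a prime, let $\theta\colon H(\Gamma_1(\fn))\to\ZZ/\ell\ZZ$ be non-zero and let $\varepsilon>0$.
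  For all but finitely many $q\in\OO$ coprime to $\fn$ with $\varphi(q)\geq\varepsilon\nm{q}$, every element of $\ZZ/\ell\ZZ$ is a difference of two of the values $\theta\{1/q,a/q\}$ with $a\in(\OO/q)^\times$.
  In particular there are at least $\sqrt{\ell}$ such values.
\end{cor}

We do not prove equidistribution, and we have no result when $\varphi(\fq)/\nm{\fq}$ tends to $0$.
The finite exceptional sets are not effective, because the proof uses compactness.
An infinite sequence of exceptional denominators $q$ would have a profinite limit $q_\infty$.
We compare the symbols for $q$ with those for $q_\infty$ at the first prime $\lambda$ where the two differ.
The smaller primes, at which they agree, provide enough relations to show that a character vanishing on $\Lambda_\fq$ is invariant under $\SL_2(F_\lambda)$.
There are at most $w$ such characters.

Some of the ingredients are borrowed.
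Moving a denominator in an arithmetic progression by unipotent matrices is a device used in~\cite{stevens} and~\cite{bettin}.
He and Yan~\cite{he_yan} compare a cusp with its rational translate and exclude invariant characters by the congruence subgroup property and central extensions.
Section~\ref{inv_sec}, a form of Ihara's lemma, follows their idea.
The treatment of exceptional characters in Section~\ref{primes_sec} is Linnik's large sieve argument.

\subsubsection*{Overview}
Section~\ref{uni_sec} collects elementary facts on congruence subgroups.
In Section~\ref{inv_sec} we bound the group of invariant characters, and in Section~\ref{primes_sec} we represent residue classes by products of primes from a given set.
Section~\ref{comp_sec} contains the comparison of $q$ with $q_\infty$, which is the central step.
Theorem~\ref{main_thm} is deduced in Section~\ref{gen_sec} and Theorem~\ref{lval_thm} in Section~\ref{lval_sec}.
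The examples in Section~\ref{ex_sec} show in which respects Theorem~\ref{main_thm} is sharp.

\section{Unipotent elements and generators}\label{uni_sec}
Put $T(x)=\sm{1}{x}{0}{1}$ and $T^-(x)=\sm{1}{0}{x}{1}$.
A unipotent element of $\Gamma$ fixes a cusp, so its class in $H(\Gamma)$ is zero.

\begin{lem}\label{uni_lem}
  Let $\Gamma$ be $\Gamma(\fn)$ or $\Gamma_1(\fn)$ and let $M\in\fn$ be non-zero.
  Then $\Gamma$ is generated by $\Gamma(M)$ and unipotent elements.
\end{lem}
\begin{proof}
  By the Chinese remainder theorem we may work in one local factor $A$ of $\OO/M$.
  Let $I$ be the image of $\fn$ in $A$.
  If $I=A$, we use that $\SL_2(A)$ is generated by elementary matrices.
  Otherwise an element $\sm{a}{b}{c}{*}$ in the image of $\Gamma$ has $a=1+x$ with $x\in I$, and it equals $T^-(c/a)\,\sm{a}{0}{0}{1/a}\,T(b/a)$.
  So two such elements with the same $a$ differ by elementary matrices coming from $\Gamma$.
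  One of them is the unipotent matrix $\sm{1+x}{-x}{x}{1-x}$.
\end{proof}

Hence $H(\Gamma(M))\to H(\Gamma)$ is surjective.
As this map preserves closed symbols, it suffices to prove Theorem~\ref{main_thm} for $\Gamma=\Gamma(N)$, where $N$ is a positive integer divisible by $6$.

\begin{lem}\label{row_lem}
  Two unimodular rows that are congruent modulo $\fn$ are the bottom rows of matrices in $\SL_2(\OO)$ that are congruent modulo $\fn$.
  The same holds for columns.
\end{lem}
\begin{proof}
  For any completions $g$ and $g'$ we have $g'g^{-1}\equiv T(x)\pmod{\fn}$ for some $x\in\OO$.
  Replace $g'$ by $T(-x)g'$.
  For columns, transpose.
\end{proof}

If $q$ is coprime to $\fn$, a translation brings a cusp $a/q$ of denominator $q$ to one with $a\in\fn$.
By the lemma, all these cusps are then $\Gamma_1(\fn)$-equivalent.
So the symbols in Corollary~\ref{main_cor} are defined, and they depend only on $a$ modulo $q$.

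\begin{lem}\label{gen_lem}
  For $L\in\OO$ with $\nm{L}\geq 2$, the group $\Gamma(L)$ is generated by matrices whose entries have norm at most $\nm{L}^{O(1)}$, where the implied constant depends only on $F$.
\end{lem}
\begin{proof}
  Let $g\in\SL_2(\OO/L)$.
  After multiplication on the left by some $T^-(x)$, its lower left entry is a unit, and then it has the form $T(x_1)T^-(x_2)T(x_3)$.
  Every class modulo $L$ has a representative of norm $O(\nm{L})$.
  So $\Gamma(L)$ has coset representatives with entries of norm $\nm{L}^{O(1)}$.
  Now apply Schreier's lemma to a fixed finite generating set of $\SL_2(\OO)$.
\end{proof}

\section{Invariant characters using central extensions}\label{inv_sec}
Let $\Af$ be the ring of finite ad\`eles of $F$, and let $K(M)$ be the closure of $\Gamma(M)$ in $\SL_2(\Af)$.
Consider the torsion group
\[
  V=\varinjlim_M\ \Hom\bigl(\Gamma(M),\QQ/\ZZ\bigr),
\]
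where the limit is taken under restriction.
The group $\GL_2(F)$ acts on $V$ by $(g\psi)(\gamma)=\psi(g^{-1}\gamma g)$, and a character of $\Gamma(M)$ is fixed by $\Gamma(M)$.
By strong approximation, the action of $\SL_2(F)$ extends to $\SL_2(\Af)$ in such a way that a character of $\Gamma(M)$ is fixed by $K(M)$.
Let $V_0$ be the subgroup fixed by $\SL_2(F)$, or equivalently by $\SL_2(\Af)$.

We use three known theorems.
Here $\fp$ is any prime of $F$ and $\mu(F_\fp)$ is the group of roots of unity in the completion.
\begin{enumerate}[label=(\roman*)]
  \item (Serre~\cite[Th\'eor\`eme~2]{serre}.) Let $\OO[1/\fp]$ be the ring of elements of $F$ that are integral outside $\fp$. Every subgroup of finite index in $\SL_2(\OO[1/\fp])$ is a congruence subgroup.
  \item (Moore~\cite{moore}.) The group $\SL_2(F_\fp)$ has a universal topological central extension, with kernel $\mu(F_\fp)$.
  \item (Moore~\cite{moore}; see also the Main Theorem of~\cite{pr}.) For $F=\QQ$, a topological central extension of $\SL_2(\Af)$ by $\RR/\ZZ$ that splits over $\SL_2(\QQ)$ is trivial.
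\end{enumerate}

\begin{prop}\label{inv_prop}
  For every prime $\fp$, the subgroup of $V$ fixed by $\SL_2(F_\fp)$ equals $V_0$.
  It is cyclic of order dividing $w$.
\end{prop}
\begin{proof}
  Let $V_\fp$ be this subgroup and let $W\subset V_\fp$ be a finite subgroup.
  For a suitable $M$ we may identify $W$ with a group of characters of $\Gamma(M)$.
  Let $A$ be the dual of $W$ and let $\epsilon\colon\Gamma(M)\to A$ be the evaluation map.
  Since $W$ injects into $V$, the map $\epsilon$ is surjective on $\Gamma(M')$ for every multiple $M'$ of $M$.

  Let $K^\fp(M)$ be the part of $K(M)$ away from $\fp$.
  Put $\mathcal{G}=\SL_2(F_\fp)\times K^\fp(M)$ and $\Sigma=\mathcal{G}\cap\SL_2(F)$.
  As $\Sigma$ fixes $W$ pointwise, the groups $\Gamma(M')\cap\ker\epsilon$ form a basis of neighbourhoods of $1$ for a group topology on $\Sigma$.
  The completion $\tilde\Sigma$ contains $K(M)\times A$ as an open subgroup, and it is a central extension
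  \begin{equation}\label{ext_eq}
    1\longrightarrow A\longrightarrow\tilde\Sigma\longrightarrow\mathcal{G}\longrightarrow 1 .
  \end{equation}
  Let $E$ be the preimage of $\SL_2(F_\fp)$.
  By~(ii), its commutator subgroup $E'$ is the image of the universal extension.
  So $E'$ is open in $E$, it maps onto $\SL_2(F_\fp)$, and $A\cap E'$ is a quotient of $\mu(F_\fp)$.
  The group $\tilde\Sigma/E'$ is a profinite extension of $K^\fp(M)$ by $A/(A\cap E')$ in which $\Sigma$ is dense.
  By~(i), the profinite completion of $\Sigma$ is $K^\fp(M)$.
  Hence $A\subset E'$.
  This shows that $V_\fp$ is cyclic of order dividing $\#\mu(F_\fp)$.

  As $\SL_2(F_\fp)$ is normal in $\SL_2(\Af)$, the cyclic group $V_\fp$ is stable under $\SL_2(F)$.
  The latter is perfect and so acts trivially.
  Thus $V_\fp=V_0$ for every $\fp$.
  If $V_0$ has order $n$, then every prime splits completely in $F(\zeta_n)/F$, and so $\zeta_n\in F$.
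  This proves the proposition for imaginary quadratic $F$.

  For $F=\QQ$, form the extension~\eqref{ext_eq} with $W=V_0$, $\mathcal{G}=\SL_2(\Af)$ and $\Sigma=\SL_2(\QQ)$.
  Embed the cyclic group $A$ in $\RR/\ZZ$.
  By~(iii), this embedding extends to a continuous homomorphism $\tilde\Sigma\to\RR/\ZZ$.
  It vanishes on the dense perfect subgroup $\Sigma$, so $A=0$.
\end{proof}

\begin{cor}\label{inv_cor}
  Let $\lambda$ be a prime element not dividing $N$ and let $\sigma=T(Nt/\lambda)$, where $t\in\OO$ is not divisible by $\lambda$.
  Let $\psi$ be a character of $\Gamma(N)$ with values in $\QQ/\ZZ$ such that $\psi(\sigma^{-1}\gamma\sigma)=\psi(\gamma)$ for all $\gamma\in\Gamma(N\lambda^2)$.
  Then the image of $\psi$ in $V$ lies in $V_0$.
\end{cor}
\begin{proof}
  Note that $\sigma^{-1}\Gamma(N\lambda^2)\sigma\subset\Gamma(N)$.
  The stabiliser of $\psi$ in $\SL_2(\Af)$ contains $K(N)$ and $\sigma$.
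  The part of $\sigma$ away from $\lambda$ lies in $K(N)$, so the stabiliser contains the component $\sigma_\lambda$.
  This does not belong to $\SL_2(\OO_\lambda)$, which is a maximal subgroup of $\SL_2(F_\lambda)$.
  So $\psi$ is fixed by $\SL_2(F_\lambda)$ and the proposition applies.
\end{proof}

\section{Products of primes in residue classes}\label{primes_sec}
We will have no control over the set of primes at our disposal apart from its size.
The next lemma shows that this is enough, provided that the modulus avoids a small set of primes.

\begin{lem}\label{prod_lem}
  For every $C\geq1$ there is an integer $k=k(C)$ such that the following holds for all sufficiently large $y$.
  Let $R$ be a set of at least $y/(\log y)^2$ pairwise non-associate prime elements of norm at most $2y$.
  Let $m_0\in\OO$ be coprime to all of them, with $\nm{m_0}\leq y^C$.
  Then there are a class $c\in(\OO/m_0)^\times$ and a set $\mathcal{E}$ of at most $y^{1/2}$ prime ideals not dividing $m_0$ with the following property.

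  Suppose that $m_1\in\OO$ is coprime to $m_0$ and to all members of $R$ and $\mathcal{E}$, and that $\nm{m_0m_1}\leq y^C$.
  Then for every $z\in(\OO/m_1)^\times$, some product of $k$ distinct elements of $R$ is congruent to $c$ modulo $m_0$ and to $z$ modulo $m_1$.
\end{lem}
\begin{proof}
  Put $Q=y^C$.
  Let $\mathcal{X}$ be the set of primitive characters of the groups $(\OO/\ff)^\times$ with $\nm{\ff}\leq Q$, extended by zero to $\OO$.
  It has $O(Q^2)$ elements.
  For distinct $\chi,\chi'\in\mathcal{X}$, the function $\chi\bar\chi'$ has mean zero and is periodic modulo a positive integer at most $Q^2$.
  So its sum over $\nm{\alpha}\leq X$ is $O(Q^2X^{1/2})$ for $X\geq Q^8$.
  The Gram matrix of $\mathcal{X}$ on this range therefore has absolute row sums $O(X)$, which gives
  \[
    \sum_{\chi\in\mathcal{X}}\ \Bigl\lvert\sum_{\nm{\alpha}\leq X}b_\alpha\chi(\alpha)\Bigr\rvert^2\ll X\sum_\alpha\lvert b_\alpha\rvert^2
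  \]
  for all complex numbers $b_\alpha$.

  Let $S(\chi)$ be the average of $\chi$ over $R$.
  Take $j=\lceil 8C\rceil$ and $X=(2y)^j$, and let $b_\alpha$ be the number of $j$-tuples from $R$ with product $\alpha$.
  Then $\sum b_\alpha^2\leq j!\,\lvert R\rvert^j$, and so
  \[
    \sum_{\chi\in\mathcal{X}}\lvert S(\chi)\rvert^{2j}\ll_C(\log y)^{2j}.
  \]
  Put $\eta=1/(8j)$ and call $\chi\in\mathcal{X}$ \emph{exceptional} if $\lvert S(\chi)\rvert>y^{-\eta}$.
  For large $y$ there are at most $y^{1/2}$ exceptional characters.
  Whenever the conductor of one of them has a prime factor not dividing $m_0$, put one such factor into $\mathcal{E}$.
  Choose $k$ with $(k-2)\eta\geq C+1$.
  Let $c$ be a most frequent class modulo $m_0$ among the products of $k$-tuples from $R$.

  Now let $m_1$ and $z$ be given.
  Let $z'$ be the class modulo $m_0m_1$ that we wish to represent, and put $\Phi=\varphi(m_0m_1)$.
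  The number of $k$-tuples from $R$ with product $z'$ is
  \[
    \frac{\lvert R\rvert^k}{\Phi}\sum_{\chi\bmod m_0m_1}\bar\chi(z')\,S(\chi)^k .
  \]
  The characters that factor through $m_0$ contribute at least $1$ to the sum, by the choice of $c$.
  By the choice of $\mathcal{E}$, none of the others is induced by an exceptional character, so they contribute at most $Qy^{-k\eta}\leq 1/y$ in absolute value.
  Hence there are at least $\lvert R\rvert^k/(2\Phi)$ such tuples.

  The same formula shows that any class is the product of at most $(y^{1/2}+1)\lvert R\rvert^{k-2}/\Phi$ tuples of length $k-2$.
  So at most $k^2(y^{1/2}+1)\lvert R\rvert^{k-1}/\Phi$ of our tuples have a repeated entry.
  For large $y$ this is less than $\lvert R\rvert^k/(2\Phi)$.
\end{proof}

To avoid the set $\mathcal{E}$ we use Brun's sieve in the following form, a consequence of the fundamental lemma~\cite[Theorem~2.5]{hr}.
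There is an absolute constant $a\geq 2$ such that, for large $z$, at least $z^a/(\log z)^3$ integers in $[1,z^a]$ remain after removing at most two classes modulo each prime $p$ with $5\leq p\leq z$.

\begin{lem}\label{sieve_lem}
  Let $e,f\in\OO$ be coprime and let $\mathcal{T}$ be a set of $O(y)$ prime ideals not dividing $6$.
  If $y$ is large, independently of $e$ and $f$, there is an integer $1\leq\nu\leq y^{2a}$ such that $e+\nu f$ lies in no member of $\mathcal{T}$.
\end{lem}
\begin{proof}
  A member of $\mathcal{T}$ above $p$ excludes at most one class of $\nu$ modulo $p$, and at most two members lie above $p$.
  Apply the sieve with $z=y^2$.
  The primes $p>z$ remove only $O(y\,z^{a-1})=O(z^{a-1/2})$ further integers.
\end{proof}

\section{Comparison with a profinite denominator}\label{comp_sec}
In this section $\Gamma=\Gamma(N)$ with $6\mid N$, and $H=H(\Gamma)$.
We write $[\gamma]$ for the class of $\gamma\in\Gamma$ in $H$.
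Let $\fq_1,\fq_2,\dots$ be distinct ideals with $\varphi(\fq_i)\geq\varepsilon\nm{\fq_i}$, so that $\sum_{\fp\mid\fq_i}1/\nm{\fp}\leq\log(1/\varepsilon)$.
After passing to a subsequence we may assume the following.
\begin{itemize}
  \item There is an integral ideal $\fa$ such that $\fa\fq_i=q_i\OO$ is principal for all $i$.
  \item There is a non-zero $s_0\in\OO$ such that $q_i\OO+s_0\OO=\fa$ for all $i$.
  \item The $q_i$ converge to an element $q_\infty$ of the profinite completion $\hat\OO$.
\end{itemize}
For the second point, note that $\sum1/\nm{\fp}$ diverges over the primes in the class of $\fa^{-1}$.
So one of them, say $\fp_0$, is coprime to infinitely many $\fq_i$, and we take $s_0\OO=\fa\fp_0$.

There is a constant $B$ such that $\sum_{\fp\mid q_i}1/\nm{\fp}\leq B$ for all $i$.
The same bound holds for $q_\infty$, since a prime dividing $q_\infty$ divides $q_i$ for all large $i$.

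Let $\mathcal{V}$ be the set of column vectors in $\OO^2$ whose entries generate $\fa$.
The group $\SL_2(\OO)$ acts transitively on $\mathcal{V}$, so $\Gamma$ has finitely many orbits.
If $v'=\gamma v$ with $\gamma\in\Gamma$, we write $\{v,v'\}=[\gamma]$; this is the closed symbol between the corresponding cusps.
A vector in $\mathcal{V}$ with second entry $q_i$ gives a cusp of denominator $\fq_i$.

The following notion replaces the cusps of denominator $q_\infty$.
Call $v\in\mathcal{V}$ \emph{stable} if, for all sufficiently large $i$, some unipotent element of $\Gamma$ carries $v$ to a vector with second entry $q_i$.
We count the identity as unipotent.

\begin{lem}\label{stable_lem}
  Let $g\in\SL_2(\OO)$ have bottom row $(r,e)$ and let $x=\binom{b}{s}\in\mathcal{V}$, with $rs\neq0$.
  If $rb+es\equiv q_\infty\pmod{Nrs}$, then $gx$ is stable.
\end{lem}
\begin{proof}
  For large $i$ we have $q_i=rb+es+Nrs\,h$ with $h\in\OO$.
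  This is the second entry of the image of $gx$ under $g\,T(Nh)\,g^{-1}\in\Gamma$.
\end{proof}

\begin{prop}\label{comp_prop}
  Let $n\geq1$.
  For every sufficiently large $i$ there are $\lambda$ and $\sigma$ as in Corollary~\ref{inv_cor}, a matrix $g_0\in\SL_2(\OO)$, an element $h_0\in H$ and a generating set $\mathcal{S}$ of $\Gamma(N\lambda^2)$ with the following property.
  Define a homomorphism $D\colon\Gamma(N\lambda^2)\to H$ by
  \[
    D(\gamma)=[g_0\sigma^{-1}\gamma\sigma g_0^{-1}]-[g_0\gamma g_0^{-1}].
  \]
  If $\gamma$ is the identity or a product of at most $n$ elements of $\mathcal{S}$, then
  \[
    h_0+D(\gamma)=\{v,v'\}
  \]
  for some $\Gamma$-equivalent $v,v'\in\mathcal{V}$, where $v$ has second entry $q_i$ and $v'$ is stable.
\end{prop}
\begin{proof}
  Write $q=q_i$ and $d=q-q_\infty\in\hat\OO$.
  For large $i$ we have $Ns_0\mid d$.
  All constants below are independent of $i$.

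  \textit{Step 1: The prime $\lambda$.}
  Let $\mathcal{P}$ be the set of prime elements congruent to $1$ modulo $N$.
  They are pairwise non-associate.
  By Mertens's theorem for ray classes, the sum of $1/\nm{\pi}$ over the $\pi\in\mathcal{P}$ with $\nm{\pi}\leq X$ is $\beta\log\log X+O(1)$ for some $\beta>0$.

  Let $\lambda$ be an element of $\mathcal{P}$ of least norm that divides none of $q$, $q_\infty$ and $d$.
  It exists for all but at most one $i$.
  Indeed, if it failed to exist for two indices $i\neq j$, every $\pi\in\mathcal{P}$ would divide $q_\infty$ or $q_iq_j(q_i-q_j)$, and the above sum would be bounded.
  The norm $Z=\nm{\lambda}$ tends to infinity with $i$, because $d$ tends to $0$.

  Every $\pi\in\mathcal{P}$ with $\nm{\pi}<Z$ and $\pi\nmid qq_\infty$ divides $d$.
  Choose a constant $C_0$ so large that the sum of $1/\nm{\pi}$ over $Z^{1/C_0}<\nm{\pi}<Z$ is at least $2B+1$ for large $Z$.
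  The elements in this range that divide $d$ but not $q$ then contribute at least $1$.
  The range is covered by at most $2\log Z$ intervals $(y,2y]$ with $y\geq Z^{1/C_0}$.
  So for one such $y$ the set
  \[
    R=\bigl\{\pi\in\mathcal{P}\bigm\vert y<\nm{\pi}\leq2y,\ \pi\mid d,\ \pi\nmid q\bigr\}
  \]
  has at least $y/(2C_0\log y)$ elements.
  We have $\nm{\lambda}\leq y^{C_0}$, and $y$ tends to infinity with $i$.
  For large $i$ the elements of $R$ are coprime to $N\lambda s_0$.

  \textit{Step 2: The matrices $\sigma$ and $g_0$.}
  Let $C_1>C_0$ be a constant, to be fixed in Step~3, and put $C_2=C_0+k(C_1)+1$.
  Split $R$ into two halves $R'$ and $R_2$.
  Lemma~\ref{prod_lem}, applied to $R_2$, $C_2$ and $m_0=N\lambda$, gives a class $c_2$ and a set $\mathcal{E}_2$.
  Let $R_1$ be the set of elements of $R'$ that lie in no member of $\mathcal{E}_2$.
  The same lemma, applied to $R_1$, $C_1$ and $m_0=N\lambda$, gives a class $c_1$ and a set $\mathcal{E}_1$.

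  Represent $c_1$ by an element of $\OO$ of norm $O(\nm{N\lambda})$.
  Choose $e_0\in\OO$ of norm $O(\nm{N\lambda c_1})$ and $t\in\OO$ such that
  \begin{equation}\label{choice_eq}
    e_0\equiv1\pmod{Nc_1},\qquad s_0c_2e_0\equiv q\pmod{\lambda},\qquad Nt\,s_0c_1c_2\equiv-d\pmod{\lambda}.
  \end{equation}
  Then $\lambda\nmid t$, and $e_0$ is coprime to $N\lambda c_1$.
  Put $\sigma=T(Nt/\lambda)$ and consider the rows
  \[
    \rho=(\lambda c_1,\,e_0)\qquad\text{and}\qquad\rho\sigma=(\lambda c_1,\,e_0+Ntc_1).
  \]
  The first is unimodular.
  So is the second, because $s_0c_2(e_0+Ntc_1)\equiv q_\infty\not\equiv0\pmod{\lambda}$.
  By Lemma~\ref{row_lem} they are the bottom rows of matrices $g_0$ and $g_0'$ in $\SL_2(\OO)$ that are congruent modulo $N$.
  Put $h_0=[g_0'g_0^{-1}]$ and $L=N\lambda^2$, and let $\mathcal{S}$ be the generating set of $\Gamma(L)$ from Lemma~\ref{gen_lem}.

  \textit{Step 3: Adjusting $\gamma$.}
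  Let $\gamma$ be as in the statement.
  Multiplying $\gamma$ by a unipotent element of $\Gamma(L)$ does not change $D(\gamma)$.
  Since $\rho\gamma\equiv\rho\pmod{L}$, we may write
  \[
    \rho\gamma=(r,e),\qquad r=\lambda r_1,\qquad r_1\equiv c_1\pmod{N\lambda},\qquad e\equiv e_0\pmod{L}.
  \]
  In particular $e$ is coprime to $Lr$.
  Both $r$ and $e$ have norm at most $y^{O(1)}$, with an exponent that does not depend on $C_1$.

  Replacing $\gamma$ by $\gamma T(L\nu)$ replaces $e$ by $e+\nu Lr$.
  By Lemma~\ref{sieve_lem} we may therefore assume that $e$ is coprime to all members of $R_1$ and $\mathcal{E}_1$.
  Its norm is still at most $y^{O(1)}$, with an exponent independent of $C_1$ and of $\gamma$.
  We now fix $C_1$ so that $\nm{N\lambda e}\leq y^{C_1}$.

  Replacing $\gamma$ by $\gamma T^-(Lh)$ with $h\in\OO$ keeps $e$ and replaces $r_1$ by $r_1+N\lambda eh$.
  By Lemma~\ref{prod_lem} with $m_1=e$, we may therefore assume that $r_1$ is a product of $k(C_1)$ distinct elements of $R_1$.

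  \textit{Step 4: The two vectors.}
  Now $\nm{N\lambda r_1}\leq y^{C_2}$, and $r_1$ is coprime to $N\lambda$, to $qs_0e$ and to all members of $R_2$ and $\mathcal{E}_2$.
  Lemma~\ref{prod_lem} with $m_1=r_1$ gives a product $s_1$ of distinct elements of $R_2$ such that
  \[
    s_1\equiv c_2\pmod{N\lambda}\qquad\text{and}\qquad es_0s_1\equiv q\pmod{r_1}.
  \]
  Put $s=s_0s_1$.
  By~\eqref{choice_eq} we also have $es\equiv q\pmod{\lambda}$, so $b=(q-es)/r$ lies in $\OO$.
  As $r$ is coprime to $s$, and $s_1$ is coprime to $q$, we get
  \[
    b\OO+s\OO=q\OO+s\OO=q\OO+s_0\OO=\fa .
  \]
  Thus $x=\binom{b}{s}$ belongs to $\mathcal{V}$.

  The matrices $g=g_0\gamma$ and $g'=g_0'\sigma^{-1}\gamma\sigma$ lie in $\SL_2(\OO)$ and are congruent modulo $N$.
  Their bottom rows are $(r,e)$ and $(r,e)\sigma=(r,\,e+Ntr_1)$.
  Put $v=gx$ and $v'=g'x$.
  Then
  \[
    \{v,v'\}=[g'g^{-1}]=\bigl[g_0'g_0^{-1}\cdot g_0\sigma^{-1}\gamma\sigma g_0^{-1}\cdot g_0\gamma^{-1}g_0^{-1}\bigr]=h_0+D(\gamma).
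  \]
  The second entry of $v$ is $q$ and that of $v'$ is $q+Ntr_1s$.
  By Lemma~\ref{stable_lem}, it remains to check that
  \[
    d+Ntr_1s\equiv0\pmod{\lambda\cdot Nr_1s}.
  \]
  The element $r_1s_1$ is a product of distinct primes that divide $d$ and are coprime to $Ns_0$.
  So $Nr_1s$ divides $d$, and the congruence holds modulo $Nr_1s$.
  Modulo $\lambda$ it is the last condition in~\eqref{choice_eq}.
  Since $\lambda$ is coprime to $Nr_1s$, the proof is complete.
\end{proof}

\section{Generation of the homology}\label{gen_sec}
We keep $\Gamma=\Gamma(N)$ with $6\mid N$.
By Lemma~\ref{uni_lem}, the map $\Hom(H,\QQ/\ZZ)\to V$ is injective, and we regard it as an inclusion.
We prove a slightly more precise form of the main theorem.

\begin{thm}\label{precise_thm}
  Let $\varepsilon>0$ and let $m\geq 1$ be coprime to $w$.
  For all but finitely many $\fq$ with $\varphi(\fq)\geq\varepsilon\nm{\fq}$, every homomorphism $H\to\QQ/\ZZ$ that vanishes on $\Lambda_\fq(\Gamma)$ lies in $V_0$, and statement~b) of Theorem~\ref{main_thm} holds.
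\end{thm}
\begin{proof}
  Otherwise there is an infinite sequence of counterexamples $\fq_i$, which we may take as in Section~\ref{comp_sec}.
  Let $\Lambda_\infty\subset H$ be generated by the symbols between $\Gamma$-equivalent stable vectors.
  This group is finitely generated, $H/mH$ is finite, and there are finitely many orbits in $\mathcal{V}$.
  So there is a finite set $\mathcal{W}$ of stable vectors with two properties.
  The symbols between equivalent elements of $\mathcal{W}$ generate $\Lambda_\infty$, and every stable $v'$ is equivalent to some $z\in\mathcal{W}$ with $\{v',z\}\in mH$.

  Fix a large $i$.
  For each $z\in\mathcal{W}$ there is then an equivalent vector $z^*$ with second entry $q_i$ and $\{z,z^*\}=0$.
  In particular $\Lambda_\infty\subset\Lambda_{\fq_i}(\Gamma)$.
  Suppose that $v$ has second entry $q_i$ and is equivalent to a stable $v'$.
  With $z$ as above,
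  \[
    \{v,v'\}=\{v,z^*\}-\{v',z\}.
  \]
  Hence $\{v,v'\}$ lies in $\Lambda_{\fq_i}(\Gamma)$, and it is congruent modulo $mH$ to a single symbol between cusps of denominator $\fq_i$.

  Apply Proposition~\ref{comp_prop} with $n=\#(H/mH)$.
  If a character $\theta\colon H\to\QQ/\ZZ$ vanishes on the image of $D$, then $\psi(\gamma)=\theta([g_0\gamma g_0^{-1}])$ satisfies the hypothesis of Corollary~\ref{inv_cor}.
  Therefore
  \begin{equation}\label{kill_eq}
    \theta\circ D=0\quad\Longrightarrow\quad\theta\in V_0 .
  \end{equation}

  Taking $\gamma=1$ in the proposition gives $h_0\in\Lambda_{\fq_i}(\Gamma)$.
  Taking $\gamma\in\mathcal{S}$ then shows that the image of $D$ lies in $\Lambda_{\fq_i}(\Gamma)$.
  So the first assertion holds for $\fq_i$ by~\eqref{kill_eq}.

  By Proposition~\ref{inv_prop}, the group $V_0$ has no non-zero element killed by $m$.
  So~\eqref{kill_eq} shows that $D$ is surjective modulo $mH$.
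  Every element of $H/mH$ is thus a sum of at most $n$ elements of $D(\mathcal{S})$.
  Hence every class has the form $h_0+D(\gamma)$ with $\gamma$ as in the proposition, and the second assertion holds for $\fq_i$ too.
  This contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_thm} and Corollary~\ref{main_cor}]
  As noted after Lemma~\ref{uni_lem}, we may take $\Gamma=\Gamma(N)$ with $6\mid N$.
  By Theorem~\ref{precise_thm}, the group $\Hom\bigl(H/\Lambda_\fq(\Gamma),\QQ/\ZZ\bigr)$ embeds in $V_0$, which is cyclic of order dividing $w$.
  As $H$ is finitely generated, this proves~a).
  Part~b) is contained in Theorem~\ref{precise_thm}.
  The corollary is part~b) with $m=\ell$, because $\{a/q,a'/q\}=\{1/q,a'/q\}-\{1/q,a/q\}$.
\end{proof}

\section{Non-vanishing of twisted \texorpdfstring{$L$}{L}-values}\label{lval_sec}
We first treat Birch sums for arbitrary classes in characteristic $\ell$.
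These need not be Hecke eigenclasses, nor lift to characteristic $0$.

\begin{prop}\label{birch_prop}
  Fix $\fn$ and $n\geq0$.
  For all but finitely many prime elements $q$ the following holds.
  Let $\ell$ be a prime not dividing $w(\nm{q}-1)$, let $k=\overline{\mathbb{F}}_\ell$, and let $\theta\colon H(\Gamma_1(\fn))\to k$ be a non-zero homomorphism.
  Then there are more than $n$ non-trivial characters $\chi\colon(\OO/q)^\times\to k^\times$ such that
  \[
    B(\theta,\chi)=\sum_{a\in(\OO/q)^\times}\chi(a)\,\theta\Bigl\{\frac1q,\frac aq\Bigr\}\neq0 .
  \]
\end{prop}
\begin{proof}
  Put $M=2^n\nm{\fn}$.
  We exclude the $q$ that divide $2M$ and the finitely many for which Theorem~\ref{main_thm}\,a) fails for $\Gamma(M)$.

  Suppose that at most $n$ non-trivial characters have $B(\theta,\chi)\neq0$.
  Let $P(X)=\sum_jp_jX^j$ be the product of $X-\chi(2)^{-1}$ over these characters.
  The sum of the function
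  \begin{equation}\label{const_eq}
    a\longmapsto\sum_jp_j\,\theta\Bigl\{\frac1q,\frac{2^ja}{q}\Bigr\}
  \end{equation}
  against a non-trivial $\chi$ is $P(\chi(2)^{-1})\,B(\theta,\chi)=0$.
  Since $\ell\nmid\nm{q}-1$, the function is constant.

  Let $\delta=\sm{2}{0}{0}{1}$.
  For $0\leq j\leq n$, the formula $\theta_j(\gamma)=\theta(\delta^j\gamma\delta^{-j})$ defines a homomorphism on $H(\Gamma(M))$ with $\theta_j\{x,x'\}=\theta\{2^jx,2^jx'\}$.
  As~\eqref{const_eq} is constant, $\sum p_j\theta_j$ vanishes on $\Lambda_{q\OO}(\Gamma(M))$.
  It is therefore zero, because $\ell\nmid w$.

  View $\theta$ in $V[\ell]\otimes_{\mathbb{F}_\ell}k$, where it is non-zero by Lemma~\ref{uni_lem}.
  We have shown that $P(\delta^{-1})\theta=0$, and $P(0)\neq0$.
  So the $\delta^j\theta$ with $j\in\ZZ$ span a space of finite dimension.
  Its pointwise stabiliser in $\SL_2(\Af)$ is open and normalised by $\delta$.
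  For a prime $\fp\mid2$, it therefore contains $T(x)$ and $T^-(x)$ for all $x\in F_\fp$, and hence all of $\SL_2(F_\fp)$.
  Proposition~\ref{inv_prop} gives $\theta\in V_0[\ell]\otimes k=0$, a contradiction.
\end{proof}

Now let $F$ be imaginary quadratic of class number one and discriminant $\Delta$.
Put $\mathbf{e}(x)=\exp\bigl(2\pi i\Tr(x/\sqrt{\Delta})\bigr)$ and $G(\chi)=\sum_a\chi(a)\,\mathbf{e}(a/q)$.
Let $f$ be a newform as in Theorem~\ref{lval_thm}, with coefficients $c(\alpha)$ depending only on the ideal $\alpha\OO$.
We recall two standard facts; see~\cite{cw} and~\cite{hida}.
First, $f$ gives a closed $\Gamma_1(\fn)$-invariant $1$-form $\omega_f$ on hyperbolic space, which we scale so that
\begin{equation}\label{add_eq}
  \int_\infty^x\omega_f=\frac1w\sum_{\alpha\neq0}\frac{c(\alpha)\,\mathbf{e}(\alpha x)}{\nm{\alpha}^s}\,\biggr\rvert_{s=1}
\end{equation}
for $x\in F$, in the sense of analytic continuation.
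Secondly, the periods $\int_x^{\gamma x}\omega_f$ define a non-zero homomorphism on $H(\Gamma_1(\fn))$ whose values are algebraic multiples of one complex number.
Thus $\Omega_\fL$ exists for every $\fL$.

\begin{proof}[Proof of Theorem~\ref{lval_thm}]
  We may assume that $q\nmid6\fn$, so that $w$ divides $\nm{q}-1$.
  Let $\chi$ be a non-trivial character of $(\OO/q)^\times$.
  Summing~\eqref{add_eq} against $\chi$ gives Birch's formula
  \[
    \frac{1}{\Omega_\fL}\sum_{a\in(\OO/q)^\times}\chi(a)\int_{1/q}^{a/q}\omega_f=
    \begin{cases}\LL(f,\chi)&\text{if $\chi$ is trivial on $\OO^\times$,}\\0&\text{otherwise.}\end{cases}
  \]
  In particular $\LL(f,\chi)$ is $\fL$-integral.
  Let $\theta$ be the period homomorphism divided by $\Omega_\fL$ and reduced modulo $\fL$.
  It is non-zero.
  As $\fL\nmid\nm{q}-1$, reduction is a bijection on the characters of $(\OO/q)^\times$, and the left hand side reduces to $B(\theta,\chi)$.
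  The theorem follows from Proposition~\ref{birch_prop}.
\end{proof}

\section{Examples}\label{ex_sec}
The examples below show that Theorem~\ref{main_thm} needs its exceptional set, that it fails for $\Gamma_0(\fn)$, and that the bound $w$ is attained.

\begin{enumerate}[label=\textbf{Example~\arabic*}:, wide, labelindent=0pt]
\item
Up to translation there are $\varphi(\fq)$ cusps of denominator $\fq$.
So $\Lambda_\fq(\Gamma_1(\fn))$ is generated by fewer than $\varphi(\fq)$ elements, and it has infinite index whenever $\varphi(\fq)$ is at most the rank of $H(\Gamma_1(\fn))$.
For instance $X_1(13)$ has genus $2$, so the denominator $5$ is an exception for $\Gamma_1(13)$.

\item
Take $F=\QQ$ and $\Gamma=\Gamma_0(11)$.
The lower right entry modulo $11$ gives a surjection from $H(\Gamma)$ onto $(\ZZ/11\ZZ)^\times/\{\pm1\}$, whose kernel is the image of $H(\Gamma_1(11))$.
If $11\nmid q$ and $\gamma\in\Gamma$ carries one cusp of denominator $q$ to another, then this entry is $\pm1$ modulo $11$.
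So $\Lambda_{q\ZZ}(\Gamma)$ lies in the kernel.
By Theorem~\ref{main_thm} for $\Gamma_1(11)$, its index is exactly $5$ for all large $q$ coprime to $11$ with $\varphi(q)\geq\varepsilon q$.

\item
Let $F$ be imaginary quadratic of class number one.
For sufficiently divisible $N$, the power residue symbol
\[
  \kappa\sm{a}{b}{c}{d}=\Bigl(\frac ba\Bigr)_{\!w}
\]
is a character of $\Gamma=\Gamma(N)$ of order $w$, invariant under conjugation by $\SL_2(\OO)$; see Kubota~\cite{kubota} and Bass--Milnor--Serre~\cite{bms}.
Every cusp stabiliser is conjugate to a group of translations, so $\kappa$ factors through $H(\Gamma)$.

Let $q\equiv1\pmod{N}$ and let $a/q$ and $a'/q$ be $\Gamma$-equivalent cusps of denominator $q$.
Then $a\equiv a'\pmod{N}$.
After a common translation both are divisible by $N$, so $\binom{a}{q}$ and $\binom{a'}{q}$ are second columns of matrices in $\Gamma$.
Evaluating $\kappa$ on the inverses of these matrices gives
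\[
  \kappa\Bigl\{\frac aq,\frac{a'}q\Bigr\}=\Bigl(\frac aq\Bigr)_{\!w}\,\Bigl(\frac{a'}q\Bigr)_{\!w}^{-1}.
\]
If $q=\pi^{wj}$ for a prime element $\pi\equiv1\pmod N$, this is always $1$.
So $\Lambda_{q\OO}(\Gamma)$ has index exactly $w$ for all large $j$, and Theorem~\ref{precise_thm} shows that $\kappa$ generates $V_0$.

If instead $q\equiv1\pmod{N}$ is prime, the displayed symbol takes all $w$ values.
No non-trivial element of $V_0$ then vanishes on $\Lambda_{q\OO}(\Gamma)$.
By Theorem~\ref{precise_thm}, we have $\Lambda_{q\OO}(\Gamma)=H(\Gamma)$ for all but finitely many such primes.
\end{enumerate}

\end{document}
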